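\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathbb O}
\newcommand{\Ob}{\overline{\mathbb O}}
\renewcommand{\P}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\oo}{\mathfrak o}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
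\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The intermediate Jacobian fibration in arbitrary characteristic]{The intermediate Jacobian fibration of a cubic fourfold in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sacc\`a proved that the intermediate Jacobian fibration of every smooth complex cubic fourfold has a hyper-K\"ahler compactification. We show that a smooth projective symplectic compactification, flat over $\P^5$, exists for every smooth cubic fourfold over an algebraically closed field of \emph{any} characteristic, including $2$ and $3$. It is a specialization of manifolds of OG$10$-type, and a small resolution of a canonical model which is defined over an arbitrary base. We also show that these resolutions have good reduction whenever the cubic does.
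\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X\subset\P^5$ be a smooth cubic fourfold, let $B=(\P^5)^\vee$, and let $U\subset B$ be the locus of smooth hyperplane sections. The intermediate Jacobians of these sections form an abelian scheme $\pi_U:J_U\to U$. Over $\C$, Donagi and Markman \cite{DM} found a symplectic form on $J_U$. Laza, Sacc\`a and Voisin \cite{LSV} compactified $J_U$, for general $X$, to a hyper-K\"ahler manifold of OG$10$-type fibered over $B$. Sacc\`a \cite[Thm.~1.6]{Sac} then proved that such a compactification exists for every smooth $X$. Since then, her method has been turned into a general criterion \cite{Sac2}. The construction of \cite{LSV} has been extended to an explicit open set of cubics \cite{DMa} and given a modular interpretation \cite{Bot}, and the periods and twists have been computed \cite{DMS}.

These results are all in characteristic zero. The fibration itself exists in every characteristic, since intermediate Jacobians of cubic threefolds are defined over $\Z$ \cite{Ach,Ciu}. Symplectic varieties in characteristic $p$ have been studied, for example, in \cite{Yang,FLZ}. Spreading out Sacc\`a's theorem gives a compactification when $p$ exceeds an unspecified bound, but says nothing about a given prime. Her proof uses the minimal model program in dimension ten and Namikawa's deformation theory, which are not available in characteristic $p$. Our main result is that no prime and no cubic has to be excluded.

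\begin{thmintro}\label{main}
Let $X$ be a smooth cubic fourfold over an algebraically closed field $k$ of characteristic $p>0$. There is a smooth projective compactification $J$ of $J_U$ with the following properties.
\begin{enumerate}
\item $\pi_U$ extends to a flat morphism $\pi:J\to B$.
\item $J$ has a closed, everywhere non-degenerate $2$-form, for which the fibers of $\pi_U$ are Lagrangian.
\item $J$ is the special fiber of a smooth proper algebraic space over the Witt vectors of $k$ whose generic fiber is hyper-K\"ahler of OG$10$-type. In particular, $J$ is simply connected and has the $\ell$-adic Betti numbers of OG$10$.
\end{enumerate}
\end{thmintro}

This includes the Fermat cubic in characteristic $2$, where the Prym construction behind \cite{LSV} fails even for the smooth hyperplane sections \cite{Ciu}. The variety $J$ is obtained from a model that involves no choices.

\begin{thmintro}\label{canonical}
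To every family $X$ of smooth cubic fourfolds, over any scheme, one can attach a flat projective morphism $\bar J(X)\to B$ extending $\pi_U$, compatibly with base change. Over an algebraically closed field, $\bar J(X)$ is normal, its singular locus lies over a closed subset of $B$ of dimension at most $2$, and it has a projective small resolution, which is flat over $B$.
\end{thmintro}

Over a field that is not algebraically closed, a smooth projective symplectic compactification need not exist, even in characteristic zero (Remark \ref{nonclosed}). By Theorem \ref{canonical}, the resolution exists after a finite extension. It then has good reduction whenever $X$ does.

\begin{thmintro}\label{reduction}
Let $X$ be a smooth cubic fourfold over a complete discrete valuation ring $\oo$, with fraction field $K$ and algebraically closed residue field $k$ of characteristic $p>0$. Every projective small resolution of $\bar J(X_K)$, smooth over $K$, is the generic fiber of a smooth proper algebraic space over $\oo$ whose special fiber is a projective small resolution of $\bar J(X_k)$.
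\end{thmintro}

The proofs replace the minimal model program by affine charts defined over $\Z$. The charts are torus quotients of the minimal nilpotent orbit closure of $E_6$, and they are glued by translations. The cokernel of the differential of the fibration turns out to be the ring of functions on a subscheme of the singular locus of the hyperplane section. This is how the smoothness of $X$ enters. Sacc\`a's theorem is used, on suitable lifts of $X$, to find enough divisors to make the resolution projective.

Several ideas come from earlier work. The relation between $E_6$-spectral data and intermediate Jacobians of del Pezzo fibrations is due to Kanev \cite{Kan} and Friedman--Morgan--Witten \cite{FMW}; see also \cite{DDP}. We use it with Looijenga's periods of anticanonical pairs \cite{Loo}, the group-valued Higgs fields of \cite{HM,KV}, and abelianization \cite{DG}. The gluing is modeled on Mumford's construction of degenerating abelian varieties \cite{Mum}. The description of a compactification by the algebra of the theta divisor is from \cite{LSV}.

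\subsection*{Plan of the paper}
Section \ref{prelim} fixes notation and gives a normal form for cubic surfaces. In Section \ref{affine} we construct the charts. In Section \ref{overZ} we glue them to a family over the space of all cubic threefolds with isolated singularities, and in Section \ref{differential} we study its differential. The three theorems are proved in Section \ref{final}.

\section{Cubic threefolds and the group $E_6$}\label{prelim}

\subsection{Intermediate Jacobians}
Let $\mc H\subset\A^{35}_\Z$ be the open set of cubic forms in five variables defining a threefold $Y$ with finite singular locus. If $X=\{f+x_5Q=0\}$ is smooth and $Y=\{f=x_5=0\}$, then
\begin{equation}\label{Qunit}
Q \text{ does not vanish at any point of } \Sing Y.
\end{equation}
Hence $f\in\mc H$. Conversely, for $f\in \mc H$ and general $Q$ the fourfold is smooth.

If $Y$ is smooth, its surface of lines $F$ is smooth and connected, and $\dim\operatorname{Alb}F=h^1(\mc O_F)=5$ in every characteristic (\cite[(1.15)]{AK}, \cite[\S4]{DLR}). The varieties $\Jac(Y):=\operatorname{Alb}F$ thus form an abelian scheme over the locus of smooth threefolds; see also \cite{Ciu}. The image $\Theta$ of the difference map $F\times F\to\Jac(Y)$ is a relatively ample divisor with irreducible fibers. Over $\C$ it is the canonical theta divisor \cite{CG}. For very general complex $Y$, the N\'eron--Severi group of $\Jac(Y)$ is $\Z\Theta$ and its group automorphisms are $\pm1$.

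Let $I_{1,6}$ be the Picard lattice of a cubic surface, with standard basis $\epsilon_0,\dots,\epsilon_6$ and hyperplane class $h=3\epsilon_0-\sum_{i>0}\epsilon_i$. Let $\Lambda=h^\perp$, with the sign of the form changed so that roots have square $2$. We write $W$ for the Weyl group, $\alpha_1,\dots,\alpha_6$ for simple roots and $\theta$ for the highest root. We identify roots with coroots.

Let $\mc S$ be the $\Z$-scheme of smooth cubic forms $g(x_0,\dots,x_3)$ together with a marking of the Picard lattice. Consider the forms
\[
f=g+t\,q+t^2\,l+t^3c,
\]
with $q$ quadratic and $l$ linear in the $x_i$. The four partial derivatives of $g$ are linearly independent (in characteristic $3$ this uses $c_2(\Omega_{\P^2}(3))\neq0$). So a unique substitution $x_i\mapsto x_i+b_it$ moves $q$ into a chosen complement of their span.

We work locally on $\mc S$, and assume when convenient that it is affine with trivial Picard group and that a free complement has been chosen. The normalized forms are then parametrized by $\mc A=\mc S\times\A^{11}$. The map $\G_a^4\times\mc A\to\mc H$ is \'etale. By Bertini's theorem, the images of these maps cover $\mc H$ up to the action of $GL_5$. Scaling $t$ gives the coefficients of $q,l,c$ the degrees $1,2,3$.

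When $Y$ is smooth, the lines on the surface $\{t=0\}$ define the Abel--Jacobi homomorphism $\Lambda\to\Jac(Y)$. We denote by $\Theta_\lambda$ the translate of $\Theta$ by $\lambda\in\Lambda$, and we set $P_\lambda=\mc O(\Theta_\lambda-\Theta)$.

\subsection{The minimal orbit}\label{orbit}
Let $G$ be the split reductive group over $\Z$ with maximal torus $\T=\operatorname{Hom}(I_{1,6},\G_m)$ and the roots and coroots above. Its derived group $G'$ is simply connected of type $E_6$, and $h$ defines a character $\nu$ of $G$. Let $T=\operatorname{Hom}(\Lambda,\G_m)$ be the adjoint torus, and let $\T^\reg\subset\T$ be the locus where no root takes the value $1$.

Let $\OO\subset\Lie G'$ be the orbit of the root vectors $E_\alpha$. It has relative dimension $22$, and its closure $\Ob=\OO\cup\{0\}$ is the cone over a flag variety $G/P$ with Picard group $\Z\mc O(1)$. We use the following standard facts, over $\Z$ and over any field (see \cite[II.4, II.13, II.14]{Jan}).
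\begin{itemize}
\item $\Ob$ is Cohen--Macaulay and factorial, and $H^1(G/P,\mc O(n))=0$ for all $n$.
\item The coordinate ring of $\Ob$ is generated by its degree one part, which is the sum of $\Lie T$ and the lines spanned by the root coordinates $X_\alpha$. Each $X_\alpha$ is a prime element.
\item Let $N_\alpha$ be the unipotent group with roots $\{\beta:(\beta,\alpha)<0\}$. Then $(n,c)\mapsto\Ad_n(cE_\alpha)$ is an isomorphism $N_\alpha\times\G_m\cong\{X_\alpha\ne0\}$.
\item On each fiber, the locus $\{X_\alpha=0\text{ for all }\alpha<0\}$ has dimension $11$. It is the cone over the Bruhat cells of the positive roots.
\item The Kostant--Kirillov form on $\OO$ is non-degenerate, since the structure constants are $\pm1$. The functions in $\Lie T$ form the moment map for $T$.
\end{itemize}
For $e\in\OO$ we write $\exp(ue)$ for the corresponding conjugate of the root subgroup $x_\theta(u)$. This extends to a morphism $\A^1\times\Ob\to G$.

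\begin{lemma}\label{stab}
Let $e$ be a geometric point of $\OO$, and let $\Psi$ be the set of roots in the lattice generated by $\{\alpha:X_\alpha(e)\ne0\}$. Then $\Psi$ is conjugate to the root system of a connected subdiagram. The scheme-theoretic stabilizer $T_e$ is the subtorus $T_\Psi$ annihilated by $\Psi$, and the component of $\OO^{T_e}$ through $e$ is the minimal orbit $\OO_\Psi$ of type $\Psi$. If $\Psi$ has rank $r<6$ and $\dim\OO_\Psi=2m$, then $2m-r\le9$ and $m-r\le2$.
\end{lemma}
\begin{proof}
The group $T_e$ is diagonalizable, with character group $\Lambda/\Z\Psi$. Its connected centralizer is reductive with roots $\Psi$. Since taking $T_e$-invariants is exact, this centralizer acts on the smooth scheme $(G/P)^{T_e}$ with open, hence closed, orbits. So the orbit of $[e]$ contains a $T$-fixed point $[E_\beta]$, and $\beta\in\Psi$. Thus $e$ lies in the minimal orbit of a single simple factor, and $\Psi$ is irreducible.

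By the Borel--de Siebenthal classification, irreducible subsystems of $E_6$ come from subdiagrams. In particular $\Z\Psi$ is saturated. For $\Psi=A_n,D_4,D_5$ we have $(r,m)=(n,n),(4,5),(5,7)$.
\end{proof}

\subsection{Cubic surfaces with a nodal plane section}
Set $(d_1,\dots,d_6)=(1,1,2,2,2,3)$ and consider the forms
\begin{equation}\label{normal}
xyz+x^3-\nu z^3+s(y^2+a_1x^2+a_2z^2)+s^2(a_3x+a_4y+a_5z)+s^3a_6,\qquad \nu\in\G_m.
\end{equation}
The plane section $E=\{s=0\}$ is an irreducible nodal cubic, and $w=x/z$ identifies its smooth locus with $\G_m$.

\begin{lemma}\label{surfaces}
There are $a_1,\dots,a_6\in\Z[\T]^W=\Z[G]^G$ with the following properties.
\begin{enumerate}
\item The map $(\nu,a_1,\dots,a_6)$ identifies $\T^\reg$ with the scheme of markings of the smooth surfaces \eqref{normal}. A general point in the kernel of a root gives a surface with one node.
\item Every weight $\lambda$ of $a_i$ satisfies $|\langle\lambda,\alpha\rangle|\le d_i$ for all coroots $\alpha$.
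\item The map $GL_4\times\G_m\times\T^\reg\to\mc S$ is smooth, and the complement of its image $\mc S'$ has codimension at least $2$. Here $\G_m$ scales the equation.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $\xi\in\T$ put $\mu=\xi(\epsilon_0)$, $w_i=\xi(\epsilon_i)$ and $\Pi(w)=\prod_{i=1}^6(w-w_i)$, so that $\nu=\mu^3/\Pi(0)$. Parametrize the plane cubic $E_0=\{XYZ+X^3-\mu Z^3=0\}$ by $(w^2:\mu-w^3:w)$. Blowing up the points $w_1,\dots,w_6$ of $E_0$ in succession gives a family of weak del Pezzo surfaces over $\T$. A root is effective, up to sign, exactly when it takes the value $1$ on $\xi$.

A basis of the anticanonical system consists of the equation $s$ of $E_0$ and of cubics $x,y,z$ restricting on $E_0$ to
\[
\Pi w^2,\qquad \Pi(\nu-w^3),\qquad \Pi w.
\]
They satisfy a relation $xyz+x^3-\nu z^3=s\,q(x,y,z,s)$. Comparing second order terms at the node shows that the coefficient of $y^2$ in $q$ is the unit $\Pi(0)/\mu^2$. We rescale $s$, and remove the terms $sxy,syz,sxz$ by adding multiples of $s$ to $x,y,z$. This can be done in a unique way, and gives \eqref{normal}.

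The coefficients depend only on the surface, the curve $E$ and the coordinate $w$. Conversely, a marked smooth surface \eqref{normal} determines $\xi$: the value $\xi(D)$ is the product of the values of $w$ on $D\cap E$. The two constructions are inverse to each other. This proves (1) and the $W$-invariance.

(2) We may take $\alpha=\epsilon_1-\epsilon_2$ and work over $\C$. Let $w_1=c_1u$ and $w_2=c_2/u$, with all other parameters general and constant. We must show that $a_i=O(u^{d_i})$ as $u\to\infty$.

The polynomial $\Pi/u$ has a non-zero limit. So $x,y,z$ can be chosen in such a way that $x/u,y/u,z/u,s$ have linearly independent limits. The limits are the cubics through four general points of $E_0$ and a scheme of length two at the node, and they still map $\P^2$ onto a cubic surface. Hence the relation among $x/u,y/u,z/u,s$ has bounded coefficients, and it keeps them when the three mixed terms are removed. Its coefficient of $s(y/u)^2$ is a non-zero constant times $1/u$. Rescaling $s$ gives the bound.

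(3) To put a marked surface in the form \eqref{normal}, one chooses a point whose tangent section is an irreducible nodal cubic, an ordering of its branches, a smooth point $w=1$ on it, and a common scalar for the coordinates. These choices form a smooth scheme over $\mc S$. They exist for every surface in characteristic zero, and by (1) on a dense open set in every characteristic.
\end{proof}

In particular, the fibers of $\mc S\to\Spec\Z$ are irreducible.

\begin{lemma}\label{AJ}
The map $\Lambda\to\Jac(Y)$ is injective at the generic point of $\mc A$ and of each $\mc A_{\F_p}$.
\end{lemma}
\begin{proof}
The kernel is $W$-stable, so it is zero or of finite index. The pairs of skew lines spanning a smooth hyperplane section are dense in $F\times F$. In the second case $\Theta$ would therefore be finite.
\end{proof}

\section{An affine model for the complement of the theta divisor}\label{affine}

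Let $\mc N=\T^\reg\times\A^{11}$ parametrize a point $\xi$ together with polynomials $a_i(u)$ of degree at most $d_i$ such that $a_i(0)=a_i(\xi)$. Substituting $a_i(t/s)$ for $a_i$ in \eqref{normal} gives a cubic threefold. In this way $\mc N$ is the pullback of $\mc A$ to $\T^\reg$.

Set $Z=\T^\reg\times\Ob$. To a point $(\xi,e)$ we attach
\[
\varphi(u)=\exp(ue)\,\xi .
\]
By Lemma \ref{surfaces}(2), $a_i$ is a combination of characters of complex representations in which $e^{d_i+1}=0$. So $a_i(\varphi(u))$ has degree at most $d_i$, and we obtain a morphism
\[
H:Z\to\mc N
\]
over $\T^\reg$. It is $T$-invariant and respects the gradings. With $O_\infty$ the ring of power series in $1/u$, we have $\varphi\in G(O_\infty)u^\theta G(O_\infty)$ whenever $e\ne0$.

\begin{lemma}\label{flat}
$H$ is faithfully flat. Its six components of degree one form a basis of $\Lie T$ at each point of $\T^\reg$.
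\end{lemma}
\begin{proof}
The scheme $Z$ is Cohen--Macaulay and the gradings are positive. So it suffices to show that the fiber over a geometric point $(\xi,0)$ has dimension at most $11$.

Let $e\neq 0$ be a point of this fiber over an algebraically closed extension $k$. Then $\varphi$ takes values in the conjugacy class $G/\T$ of $\xi$. Hence $\varphi=g\xi g^{-1}$ for a unique $g\in G(k[u])$ with $g(0)=1$. Let $N$ be the maximal unipotent subgroup. By the Iwasawa decomposition, $g^{-1}\in u^\lambda n^{-1}G(O_\infty)$ for a unique cocharacter $\lambda$ and a unique $n\in N(k[u])$ with $n(0)=1$. It follows that
\[
n'=n\xi n^{-1}\xi^{-1}\in G(O_\infty)u^\theta G(O_\infty).
\]
In the affine Grassmannian, such elements $n'$ form the intersection of the orbit of $u^\theta$ with the semi-infinite orbit of the base point. This intersection has dimension $\operatorname{ht}\theta=11$ \cite{MV,NP}.

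Since $\xi$ is regular, $n'$ determines $n$. So $(\lambda,n')$ determines $g$, and hence $e$. The injection $e\mapsto(\lambda,n')$ commutes with the automorphisms of $k$ fixing $\xi$. Therefore $e$ has transcendence degree at most $11$ over the field of definition of $\xi$.

By flatness, the six components of degree one are linearly independent. They are $T$-invariant, which gives the second statement.
\end{proof}

\begin{lemma}\label{commute}
For fixed $\xi$, the components of $H$ Poisson commute on $\OO$.
\end{lemma}
\begin{proof}
We may work over $\C$, with an invariant form on $\Lie G$. Put $\delta=\ad e$, so that $\delta^3=0$. Take two class functions, and let $m$ and $n$ be their right-invariant gradients at $\varphi(u)$ and $\varphi(v)$. As functions of $e$ they have gradients $um-\frac{u^2}2\delta m$ and $vn-\frac{v^2}2\delta n$. Their bracket is
\[
uv\Big((\delta m,n)+\tfrac{v-u}2(\delta^2m,n)\Big).
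\]
Since $m$ and $n$ are fixed by $\varphi(u)$ and $\varphi(v)$, we have $\Ad_\xi m=\exp(-u\delta)m$ and $\Ad_\xi n=\exp(-v\delta)n$. Thus $(\exp((v-u)\delta)m,n)=(m,n)$, which says that the bracket vanishes.
\end{proof}

\begin{lemma}\label{backlund}
For each root $\alpha$ there is a $T$-equivariant isomorphism $t_\alpha:\{X_\alpha\ne0\}\to\{X_{-\alpha}\ne0\}$ over $\mc N$. If a function has weight $\lambda$ and degree $d$, its pullback has degree $d+(\lambda,\alpha)$.
\end{lemma}
\begin{proof}
Write $e=\Ad_n(cE_\alpha)$ with $n\in N_\alpha$. Then $\varphi(u)$ is conjugate to $x_\alpha(uc)\,\xi\, m$, where $m=\xi^{-1}n^{-1}\xi n$. As $\xi$ is regular, $n\mapsto m$ is an automorphism of the scheme $N_\alpha$. So $(\xi,m,c)$ are coordinates on $\{X_\alpha\neq0\}$.

The root group of $-\alpha$ commutes with $N_\alpha$, and
\[
\begin{pmatrix}1&0\\ r&1\end{pmatrix}\begin{pmatrix}a&x\\0&b\end{pmatrix}\begin{pmatrix}1&0\\-r&1\end{pmatrix}=\begin{pmatrix}b&x\\0&a\end{pmatrix}\qquad\text{if } rx=a-b.
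\]
Hence the $T$-equivariant automorphism $(\xi,m,c)\mapsto(s_\alpha\xi,m,c/\alpha(\xi))$ preserves the conjugacy class of $\varphi(u)$ for $u\ne0$. We define $t_\alpha$ by following it with conjugation by $\dot s_\alpha\alpha^\vee(c^{-1})$, where $\dot s_\alpha$ is a fixed lift of $s_\alpha$. This element depends $T$-equivariantly on $c$, and it brings $s_\alpha\xi$ back to $\xi$. Finally, $t_\alpha(be)=\Ad_{\alpha^\vee(b)}(b\,t_\alpha(e))$ for $b\in\G_m$, which gives the degrees.
\end{proof}

\begin{prop}\label{generic}
Let $K$ be the function field of $\mc N$, and let $J_K$ be the intermediate Jacobian of the generic threefold. The generic fiber $Z_K$ of $H$ is the $T$-torsor over $J_K\setminus\Theta$ whose functions of weight $\lambda$ are the sections of $P_\lambda$.
\end{prop}
\begin{proof}
Embed $K$ in $\C$, and let $Y$ and $Z_\C$ be the resulting threefold and fiber. By Lemma \ref{AJ}, there is at most one isomorphism $Z_\C/T\cong\Jac(Y)\setminus\Theta$ with the stated property. Such an isomorphism descends to $K$, so we can work over $\C$.

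\emph{Step 1: local conjugacy.} By Lemma \ref{surfaces}(1), the image $\bar\varphi:\A^1\to\T/W$ of $\varphi$ is the same for all points of $Z_\C$. We claim:
\begin{enumerate}
\item[(a)] $\bar\varphi$ meets the discriminant transversally, at general points;
\item[(b)] at infinity, $\bar\varphi$ lifts to $u^\theta\gamma$, where $\gamma\in\T(O_\infty)$ and $\alpha(\gamma(\infty))\ne1$ for all roots $\alpha\perp\theta$.
\end{enumerate}
Part (a) is Kleiman's transversality theorem for the translates of the curve $\exp(ue)$ in $G$.

For (b), conjugate $\varphi$ under $G(O_\infty)$ to $u^\theta g$ with $g\in G(O_\infty)$. Let $L$ be the centralizer of the cocharacter $\theta$, and let $N^\pm$ be the associated unipotent groups. The trace of $\Ad\varphi$ has a double pole exactly when $g(\infty)\in N^-LN^+$. In that case, conjugating repeatedly by the factors in $N^\pm$ makes them tend to $1$, and brings $\varphi$ into $u^\theta L(O_\infty)$. For a general translate this happens, and the component in $L$ is regular semisimple at infinity. This proves (b).

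Conversely, (b) forces the double pole. So \emph{every} $\varphi$ in the fiber is $G(O_\infty)$-conjugate to $u^\theta\gamma$. By (a), every $\varphi$ in the fiber takes regular values on $\A^1$, and regular sections with the same invariants are locally conjugate. Thus any two of the $\varphi$ are locally conjugate on $\P^1$.

\emph{Step 2: abelianization} (cf.\ \cite{DG}). Fix one of them, $\varphi_0$, and let $\mc T$ be its centralizer in $G'$. This is a smooth commutative group scheme over $\P^1$. Its fibers are connected, because roots are primitive in the weight lattice. Away from the points in (a) it is a torus, whose cocharacters form a local system with fiber $\Lambda$. Let $\underline\Lambda$ be the direct image of this local system on $\P^1$.

Let $C\to\P^1$ be the smooth $W$-cover obtained from $\T\to\T/W$ by pullback along $\bar\varphi$. It is connected. Indeed, for fixed $\xi$ and $u\ne0$, evaluation at $u$ is an affine surjection $\A^{11}\to\A^6$, and the fibers of $\nu$ on $\T$ are connected. So the total space of these covers over $\A^{11}$ is irreducible, and it has a section through unramified points over $u=0$.

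Since the coinvariants $\Lambda_W$ vanish, $H^2(\P^1,\underline\Lambda)=0$. The exponential sequence then shows that $\mc P=H^1(\P^1,\mc T)$ is connected. It is the generalized Prym variety, with lattice $H^1(\P^1,\underline\Lambda)$ modulo torsion.

The points of $\mc P$ classify the pairs $(\mc V,\varphi)$, with $\mc V$ a $G'$-bundle, that are locally isomorphic to the trivial bundle with $\varphi_0$. Their automorphisms are central. Let $D\subset\mc P$ be the locus where $\mc V$ is non-trivial. The elements of $G(\C[u])\cap G(O_\infty)u^\theta G(O_\infty)$ with value $1$ at $u=0$ are exactly the $\exp(ue)$ with $e\in\OO$ \cite{MOV}. Hence $Z_\C$ is the $T$-torsor over $\mc P\setminus D$ of trivializations in which $\varphi(0)=\xi$.

On $C$, the bundle $\mc V$ has a canonical Borel reduction. This gives line bundles $\mc L_\lambda$ on $C\times\mc P$, for $\lambda\in\Lambda$. The torsor $Z_\C$ corresponds to their restrictions to the point of $C$ given by $\xi$.

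\emph{Step 3: $\mc P\cong\Jac(Y)$.} Blow up $E=\{s=t=0\}$ in $Y$, and take a small resolution $\hat Y$ of the resulting node. Then $u=t/s$ defines a Lefschetz fibration $f:\hat Y\to\P^1$. It is smooth over $\infty$, where the fiber is the minimal resolution of the one-nodal surface $\{s=0\}$. Since the normalization of $E$ is rational,
\[
H^3(Y,\Z)=H^3(\hat Y,\Z)=H^1(\P^1,R^2f_*\Z).
\]
The degree gives an exact sequence $0\to\underline\Lambda\to R^2f_*\Z\to\Z\to0$. It identifies $H^3(Y,\Z)$ with the lattice of $\mc P$, compatibly with cup products up to sign.

The maps $\mc P\to\Pic C$ defined by the $\mc L_\lambda$ have finite common kernel. On lattices, they are the maps $H^3(Y,\Z)\to H^1(C,\Z)$ defined by the family of $1$-cycles of class $\lambda$ in the fibers of $f$. These are morphisms of Hodge structures, so $\mc P\cong\Jac(Y)$.

By transposition, with the appropriate sign for this isomorphism, the map $c\mapsto\mc L_\lambda|_{c\times\mc P}$ differs from the Abel--Jacobi map of this family by a constant in $\Pic\mc P$. The constant is linear in $\lambda$ and $W$-invariant, hence zero. In particular, the line bundles of the torsor are the $P_\lambda$.

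\emph{Step 4: the class of $D$.} The set $D$ is the support of the determinant divisor of $R\Gamma(\P^1,\ad\mc V(-1))$. We compute the class of this divisor by Grothendieck--Riemann--Roch, after pulling back to $C$. There $\operatorname{ch}_2(\ad\mc V)=\frac12\sum_\alpha c_1(\mc L_\alpha)^2$. By Step 3, only the K\"unneth components in $H^1(C)\otimes H^1(\mc P)$ contribute. Since
\[
\sum_\alpha(\alpha,x)(\alpha,y)=24(x,y),
\]
the class is $24$ times the cup product form, that is, $24\Theta$.

On the other hand, a non-trivial $G'$-bundle on $\P^1$ has a dominant splitting type $\lambda\ge\theta$, and so
\[
h^1(\ad\mc V(-1))=\sum_{\alpha>0}(\alpha,\lambda)\ge22.
\]
Every component of the determinant divisor therefore has multiplicity at least $22$. As the N\'eron--Severi group is $\Z\Theta$, the reduced divisor $D$ is a translate of $\Theta$.
\end{proof}

\section{A compactification over the integers}\label{overZ}

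\subsection{Gluing the charts}
Let $A=\mc O(\mc N)$ and $R=\mc O(Z)$. Both rings are factorial.

\begin{lemma}\label{primes}
Prime elements of $A$ remain prime in $R$, and they give all the prime divisors of $Z$ that do not dominate $\mc N$. The divisor of $X_\alpha$ on $Z_K$ is the preimage of $\Theta_\alpha$, and $t_\alpha$ induces the translation carrying $\Theta_\alpha$ to $\Theta$.
\end{lemma}
\begin{proof}
A unit on $Z_K$ is a $T$-eigenfunction, so it trivializes some $P_\lambda$ on $J_K\setminus\Theta$. Since $\Theta$ is irreducible and ample, Lemma \ref{AJ} gives $\lambda=0$, and the unit lies in $K^*$. By faithful flatness $R\cap K=A$. This proves the first statement.

It follows that $X_\alpha$ and $X_{-\alpha}$ define distinct prime divisors $D_+$ and $D_-$ of $J_K$. The map $t_\alpha$ induces an automorphism $t$ of the variety $J_K$ with $t(\Theta\cup D_+)=\Theta\cup D_-$. By equivariance, $t^*P_\lambda\otimes P_\lambda^{-1}$ is trivial away from $\Theta\cup D_+$. It is therefore a power of $P_\alpha$, for every $\lambda$. So the linear part of $t$ is not $-1$, and $t$ is a translation.

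As $D_+\ne D_-$, the translation is non-trivial, and so it does not preserve $\Theta$. Hence $t(D_+)=\Theta$. Thus $D_+$ is a translate of $\Theta$, and its class shows that it is $\Theta_\alpha$.
\end{proof}

Each prime divisor $\Delta\subset\mc N$ now defines a valuation $v_\Delta$ of $K(J_K)$. By Lemma \ref{backlund}, it is invariant under translation by $\Lambda$. For $\lambda=\sum\lambda_i\alpha_i$, put $D_\lambda=\sum\lambda_i(\Theta_{\alpha_i}-\Theta)$ and $\mathbf e^\lambda=\prod X_{\alpha_i}^{\lambda_i}$. Since $R$ is normal,
\begin{equation}\label{ring}
R=\bigoplus_{\lambda\in\Lambda}\big\{\phi\in H^0(J_K\setminus\Theta,\mc O(D_\lambda)) : v_\Delta(\phi)\ge0\text{ for all }\Delta\big\}\,\mathbf e^\lambda .
\end{equation}
Let $X_\lambda\in R$ be a function of weight $\lambda$ whose divisor is the closure of the preimage of $\Theta_\lambda$. It is unique up to $A^*$. We take $X_0=1$, and for roots the notation agrees with the previous one. By Lemma \ref{flat}, the $X_\lambda$ generate $R$ over $A$.

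Composing the maps $t_\alpha$ gives $T$-equivariant birational maps $t_\mu$, for $\mu\in\Lambda$. They satisfy
\begin{equation}\label{translate}
t_\mu^*X_\lambda\in A^*\cdot X_{\lambda+\mu}/X_\mu,\qquad \deg X_\lambda=\lambda^2/2 .
\end{equation}
When $\mu$ is a root, the first formula follows by comparing divisors and weights. The general case follows by composition. The second formula then follows from Lemma \ref{backlund} by induction.

Let $\tau$ be a variable, and put
\[
\tau_\lambda=X_\lambda\tau,\qquad \Gamma=A[\tau_\lambda:\lambda\in\Lambda]=\bigoplus\Gamma_{n,\kappa},
\]
where $n$ is the degree in $\tau$ and $\kappa$ is the weight. By \eqref{translate}, $\Proj\Gamma$ is covered by the open sets $Z_\mu=\{\tau_\mu\ne0\}$, and $t_\mu:Z_\mu\to Z_0=Z$ is an isomorphism.

\begin{lemma}\label{straight}
There is a $\rho>0$ such that every product $\tau_\lambda\tau_\mu$ is an $A$-linear combination of products $\tau_{\lambda'}\tau_{\mu'}$ with $\lambda'+\mu'=\lambda+\mu$ and $|\lambda'-\mu'|\le\rho$.
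\end{lemma}
\begin{proof}
The module $\Gamma_{2,\kappa}$ has finite rank, since it embeds in $H^0(J_K,\mc O(2\Theta+D_\kappa))$. It also embeds in $R$. The graded $A$-module $R$ is flat, and its graded pieces are finite over the degree zero part of $A$, so it is projective. Hence $\Gamma_{2,\kappa}$ is finitely generated. By \eqref{translate}, it suffices to consider one $\kappa$ in each class of $\Lambda/2\Lambda$.
\end{proof}

For $\chi\in\Lambda_\Q$, set
\[
M_\chi=\Proj\bigoplus_n\Gamma_{n,n\chi}.
\]
Applying Lemma \ref{straight} to two factors of a monomial $\prod\tau_{\lambda_i}$ at distance greater than $\rho$ decreases $\sum\lambda_i^2$. So this algebra is spanned by monomials in the finitely many $\tau_\lambda$ with $|\lambda-\chi|\le\rho$. It is finitely generated by Gordan's lemma, and $M_\chi$ is projective over $A$.

If $m=\prod\tau_{\lambda_i}$ has barycenter $\chi$, then the open set $\{m\ne0\}$ of $M_\chi$ is
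\begin{equation}\label{charts}
V_m\git T,\qquad\text{where } V_m=\textstyle\bigcap_i Z_{\lambda_i}.
\end{equation}
Here $V_m$ is isomorphic to a $T$-stable affine open subset of $Z$. Since $T$ is linearly reductive, these quotients commute with base change, and $M_\chi$ is normal and flat over $A$. Its generic fiber is proper and open in $J_K$, so it equals $J_K$. It has exactly one prime divisor over each $\Delta$, with valuation $v_\Delta$.

The stabilizer of a point of $V_m$ is annihilated by all $\lambda_i-\lambda_j$. Choose $\chi$ outside the locally finite union of the $\Lambda$-translates of the hyperplanes spanned by roots. By Lemma \ref{stab}, $T$ then acts freely on every $V_m$. So $M_\chi$ is smooth over $\Z$ for such \emph{general} $\chi$.

\begin{lemma}\label{neron}
The N\'eron model of $J_K$ at the generic point of $\Delta$ has irreducible special fiber, and the valuation of this fiber is $v_\Delta$.
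\end{lemma}
\begin{proof}
Take $\chi$ general and localize at $\Delta$. Let $O'$ be the local ring of the N\'eron model at a generic point of its special fiber. Since $M_\chi$ is proper and regular, the generic point of $J_K$ extends to a map from $\Spec O'$ to the locus where $M_\chi$ is smooth over the base \cite[Ch.~3]{BLR}. This locus maps to the N\'eron model, by the mapping property. So $O'$ is a local ring of $M_\chi$, and it must be the ring of $v_\Delta$.
\end{proof}

\subsection{Removing the plane section}
By Lemma \ref{neron}, formula \eqref{ring} no longer refers to the nodal curve $E$. This allows us to reach surfaces that have no such plane section, such as the Fermat surface in characteristic $2$.

From now on $A=\mc O(\mc A)$. We \emph{define} $R$ by \eqref{ring}, using the valuations of the N\'eron models and formal symbols $\mathbf e^\lambda$. We grade $R$ by scaling $t$ and giving each $\mathbf e^{\alpha_i}$ degree one. Let $H:Z=\Spec R\to\mc A$ be the structure map.

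\begin{prop}\label{model}
There is a $T$-equivariant graded isomorphism $Z\cong\mc S\times\Ob$. The map $H$ is flat, its components Poisson commute, and its components of degree one form the moment map. Formulas \eqref{translate}, Lemma \ref{straight} and the construction of $M_\chi$ are valid over $\mc A$.
\end{prop}
\begin{proof}
N\'eron models commute with smooth base change \cite[\S7.2]{BLR}, and hence so does $R$. By Lemmas \ref{surfaces}(3) and \ref{neron}, the isomorphism exists on a smooth cover of $\mc S'$.

The identity component of the automorphism group scheme of $G/P$ is the adjoint group \cite{Dem}, and the other component does not centralize $T$. So the $T$-equivariant graded isomorphisms form a torsor under $T\times\G_m$ on $\mc S'$. It is trivial, because $\Pic\mc S'=0$. Both algebras are determined by their restrictions to the complement of a subset of codimension two. The isomorphism therefore extends to $\mc S$.

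For the same reason, the assertions on the components of $H$ and the formulas \eqref{translate} extend to $\mc S$. The torsion-free module $\Gamma_{2,\kappa}$ is coherent outside codimension two, so it is finitely generated. This gives Lemma \ref{straight}.

It remains to prove flatness over all of $\mc S$. As in Lemma \ref{flat}, we bound the dimension of the fiber over $(g,0)$. For $|\lambda|>\rho$, apply Lemma \ref{straight} to $\tau_\lambda\tau_0$. By \eqref{translate}, the coefficients can be taken homogeneous of degree $(\lambda^2-(\lambda'-\mu')^2)/4>0$. So $X_\lambda$ vanishes on this fiber.

Given a point $\zeta$ of the fiber, choose $\mu$ of minimal height such that $X_\mu(\zeta)\ne0$. Then $X_\alpha(t_\mu\zeta)=0$ for all $\alpha<0$. The fiber is thus a finite union of locally closed sets, each of which embeds in the $11$-dimensional locus of \S\ref{orbit}.
\end{proof}

\begin{cor}\label{universal}
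There is a flat projective morphism $\bar{\mc J}\to\mc H$, equivariant for $GL_5\times\G_m$, which extends the abelian scheme of intermediate Jacobians and pulls back to $M_0$ on $\mc A$.
\end{cor}
\begin{proof}
On the normal scheme $M_0$, the closure of $\Theta$ is cut out by $\tau_0$. So it is $\Q$-Cartier and relatively ample. Its section algebra is
\[
\bigoplus_n\{\phi\in H^0(J_K,\mc O(n\Theta)):v_\Delta(\phi)\ge0\text{ for all }\Delta\}.
\]
With the N\'eron valuations, this formula defines an equivariant sheaf of algebras on $\mc H$, and it commutes with smooth base change. We take its $\Proj$.
\end{proof}

\section{The differential of the fibration}\label{differential}

Let $Z^\circ=\mc S\times\OO$, and let $\mc C$ be the cokernel of $dH$ on $Z^\circ$. Since $\G_a^4\times\mc A\to\mc H$ is \'etale, $\mc C$ is a quotient of the trivial bundle of cubic forms in $x_0,\dots,x_3,t$. Setting $t=1$, we view these as polynomials of degree at most $3$. As $Z^\circ\to\mc S$ is smooth, the polynomials of degree at most $2$ already generate $\mc C$.

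\begin{prop}\label{algebra}
There is a closed subscheme $\Sigma$ of the relative singular locus of the family of threefolds over $Z^\circ$ such that $\mc C=\mc O_\Sigma$, the quotient map being restriction of polynomials. At a geometric point $\zeta$, the polynomials of degree at most one span a subspace of codimension $\dim T_\zeta$ in the fiber $\mc C(\zeta)$.
\end{prop}
\begin{proof}
The quotient of $\mc C(\zeta)$ by these polynomials is the cokernel of the differential of the moment map. It is dual to $\Lie T_\zeta$, which gives the second statement. For the first, we determine the associated points of $\mc C$.

\emph{Step 1: $H$ is smooth in codimension one on each fiber over $\Spec\Z$.} Over the locus of smooth threefolds, $Z$ is a $T$-torsor over an open subset of an abelian scheme. So only the generic points of the discriminant matter. These lie over $\mc S'$, because a general threefold containing a given smooth surface is smooth. We may therefore work over $\mc N$.

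In characteristic zero the claim follows from Lemma \ref{neron}. In characteristic $p$, the proof of the first statement of Lemma \ref{primes} applies to $Z_{\F_p}$. So a prime divisor $\Delta\subset\mc N_{\F_p}$ has irreducible preimage, on which no $X_\alpha$ vanishes identically. Its preimage in $(M_\chi)_{\F_p}$ is then irreducible too. For general $\chi$ this scheme is regular, and proper over $\mc N_{\F_p}$. The zero section extends over the generic point of $\Delta$, and it passes through a smooth point of the fiber. This proves the claim.

\emph{Step 2: a resolution of $\mc C$.} The components of $H$ commute, so their Hamiltonian vector fields give a complex
\[
0\to\mc O^{11}\to T_{Z^\circ/\mc S}\xrightarrow{dH}\mc O^{11}\to\mc C\to0 .
\]
It is exact where $H$ is smooth, hence outside codimension two. By the acyclicity lemma it is exact everywhere. Thus every associated point $\eta$ of $\mc C$ has codimension two in $Z^\circ$. By Step 1, $\eta$ has characteristic zero.

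\emph{Step 3: $\eta$ lies over a generic point of the discriminant.} We use two known descriptions in characteristic zero.
\begin{itemize}
\item Over the threefolds with at most one node, the intermediate Jacobians have Mumford's partial compactification. Along the singular locus of its fibers, the equation of the discriminant pulls back to a product of two local coordinates.
\item For a general cubic fourfold, they have the compactification of \cite{LSV}.
\end{itemize}
In both cases the total space is smooth, the fibers are integral, and $\Theta$ is relatively ample (\cite[\S\S1, 4, 5]{LSV}; see also \cite{DMa}). So both families are given by the algebra of Corollary \ref{universal}.

The space of pairs consisting of a smooth cubic fourfold and a hyperplane is smooth and surjective over the stack $[\mc H/GL_5\times\G_m]$. A point of codimension at most two in this space either lies over the generic fourfold, or has codimension at most one in its $\P^5$. In the latter case the threefold has at most one node. Hence, over a characteristic zero point of $\mc A$ of codimension at most two, $M_0$ is regular and its fiber is geometrically reduced. By \eqref{ring}, $Z$ is a $T$-torsor over $M_0\setminus\Theta$ there.

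By flatness, the image of $\eta$ has codimension at most two. If the codimension were two, $\eta$ would be a generic point of its fiber, and $H$ would be smooth at $\eta$. So $\eta$ lies over a generic point of the discriminant. By the local form above, $\mc C_\eta$ is the residue field $k(\eta)$. The quotient map is the differential of the discriminant, that is, evaluation at the node.

\emph{Step 4.} We conclude that $\mc C$ is the submodule of the algebra $\prod_\eta k(\eta)$ spanned by the monomials of degree at most $3$ in the coordinates of the nodes. It is already spanned by those of degree at most $2$. So it is stable under multiplication by the coordinates, and it is the subalgebra they generate. Its spectrum $\Sigma$ is the reduced closure of the nodes.
\end{proof}

\section{A symplectic compactification for any smooth cubic fourfold}\label{final}

For a family $X$ of smooth cubic fourfolds, we define $\bar J(X)\to B$ as the pullback of $\bar{\mc J}$ by the family of hyperplane sections. Corollary \ref{universal} gives the first sentence of Theorem \ref{canonical}.

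\subsection{Local structure}
Let $X$ be defined over an algebraically closed field $k$, and write $\bar J=\bar J(X)$. Near a point of $B$, we choose coordinates on the hyperplanes by projecting from a fixed point, in such a way that $\{t=0\}$ cuts out smooth surfaces. Marking these surfaces gives an affine \'etale neighborhood $B'\to B$ and a map $B'\to\mc A$. The same construction, with $X$ varying in the space of all cubics, gives a \emph{smooth} map to $\mc A$.

By \eqref{charts}, $\bar J\times_BB'$ is covered by quotients $V\git T$, where $V$ is isomorphic to a $T$-stable affine open subset of $Z\times_{\mc A}B'$. We call these $V$ the \emph{charts}. They are flat over $B$ and Cohen--Macaulay of dimension $16$.

\begin{prop}\label{local}
A chart $V$ is smooth at every point with trivial stabilizer. The other points form a set of dimension at most $9$, whose image in $B$ has dimension at most $2$. Every scheme \'etale over $V$ is locally factorial. The last statement also holds for the charts of a smooth cubic over a discrete valuation ring with residue field $k$.
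\end{prop}
\begin{proof}
Let $\zeta\in V$ be a point that does not lie over the vertex of $\Ob$. Write $X=\{f+x_5Q=0\}$, where $\{x_5=0\}$ is the corresponding hyperplane. Up to changes of coordinates, the tangent space of $B$ consists of the forms $Ql$ with $l$ linear.

By Proposition \ref{algebra} and \eqref{Qunit}, $Q$ is a unit in the algebra $\mc C(\zeta)$. So these forms span a subspace of codimension $\dim T_\zeta$. Consequently the Zariski tangent space of $V$ at $\zeta$ has dimension
\[
16+\dim T_\zeta .
\]
This proves the first statement.

Suppose that $T_\zeta=T_\Psi$ is non-trivial, and use the notation of Lemma \ref{stab}. The non-zero weight spaces of $T_\Psi$ in the tangent space are those of $\OO$, and their dimensions add up to $22-2m$. The fixed locus therefore has dimension at most
\[
16+(6-r)-(22-2m)=2m-r\le9
\]
at $\zeta$. The components of $H$ are $T$-invariant, so they still commute on the symplectic subvariety $\OO_\Psi$. The generic fiber of $\mc S\times\OO_\Psi$ over its image in $\mc A$ thus has dimension at least $m$. By semicontinuity, so does every component of every fiber. Hence the points of type $\Psi$ map to a subset of $B$ of dimension at most $m-r\le2$.

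Now let $\zeta$ lie over the vertex. Then $f=g$ defines a cone, and by \eqref{Qunit} the coefficient of $t^2$ in $Q$ is non-zero. So the map sending $l$ to the part of $Ql$ divisible by $t^2$ is bijective. Five of the eleven equations of $V$ in $\Ob\times B'$ can therefore be solved for the coordinates of $B'$. Thus such points are isolated, and $\hat{\mc O}_{V,\zeta}$ is the quotient of $\hat{\mc O}_{\Ob,0}$ by a regular sequence of length six.

For factoriality we use two results of Grothendieck \cite[Exp.~X, XI]{SGA2}.
\begin{enumerate}
\item[(i)] A local complete intersection that is regular in codimension three is locally factorial.
\item[(ii)] Let $S$ be a complete Cohen--Macaulay local ring of dimension at least $5$, and let $x$ be a non-zero divisor in its maximal ideal. Restriction from the Picard group of the punctured spectrum of $S$ to that of $S/x$ is injective. It is bijective if the punctured spectrum of $S$ is a local complete intersection.
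\end{enumerate}
Away from the vertex, (i) applies. The punctured spectrum of $\hat{\mc O}_{\Ob,0}$ has trivial Picard group, because $\Pic(G/P)=\Z\mc O(1)$ and $H^1(G/P,\mc O(n))=0$. Applying (ii) six times gives factoriality at the vertex.

Over a discrete valuation ring, (i) and the case of a field leave only the vertices of the special fiber. There we apply the injectivity in (ii) to a uniformizer.
\end{proof}

It follows that $\bar J$ is normal. It is smooth over the complement $B^\circ$ of a closed subset of dimension at most $2$, and over $B^\circ$ the maps $V\to V\git T$ are $T$-torsors. By flatness, the preimages of $B\setminus B^\circ$ have codimension at least $3$. So Weil divisor classes on $V\git T$ correspond to $T$-linearized line bundles on $V$. A character $\chi$ of $T$ gives in this way a class $E_\chi$.

For a Weil divisor $D$ on $\bar J$, let $L_D$ be the corresponding bundle on $V$, and let $\wt_\zeta(D)$ be the character of $T_\zeta$ on its fiber at $\zeta$. If the orbit of $\zeta$ is closed, linear reductivity gives
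\begin{equation}\label{cartier}
D\text{ is Cartier at the image of }\zeta\iff\wt_\zeta(D)=0.
\end{equation}
Every character of the subtorus $T_\zeta$ extends to $T$. So $D$ is locally linearly equivalent to some $E_\chi$.

The sections of $\mc O(nD)$ on $V\git T$ are the invariant sections of $L_D^n$. Hence
\[
J_D=\Proj_{\bar J}\bigoplus_{n\ge0}\mc O(nD)
\]
is projective over $\bar J$, and locally it is the quotient of the $L_D$-semistable locus of $V$. In particular, it is flat over $B$, and it agrees with $\bar J$ over $B^\circ$ and over $U$.

We call $D$ \emph{generic} if $\wt_\zeta(D)\ne0$ for every point $\zeta$ with non-trivial stabilizer, in a fixed finite set of charts covering $\bar J$. Such points are then unstable. By Proposition \ref{local}, $J_D$ is a smooth projective small resolution of $\bar J$ whenever $D$ is generic.

\subsection{Projectivity of the resolution}
In characteristic zero, a projective small resolution is provided by Sacc\`a's theorem. Her hyper-K\"ahler compactification \cite[Thm.~1.6]{Sac} is flat over $B$, and it agrees with $\bar J$ over the sections with at most one node. So the two are isomorphic in codimension one, and $\bar J$ is a terminal symplectic variety. It has a small projective $\Q$-factorialization \cite{BCHM}. A $\Q$-factorial terminal symplectic variety birational to a hyper-K\"ahler manifold is smooth \cite[\S6]{GLR}.

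The following proposition therefore completes the proof of Theorem \ref{canonical}.

\begin{prop}\label{divisor}
If $k$ has characteristic $p>0$, then $\bar J$ has a generic Weil divisor.
\end{prop}
\begin{proof}
There are finitely many stabilizers, and the weight is locally constant on each fixed locus. So genericity asks $D$ to avoid the kernels of finitely many homomorphisms to lattices. It is enough to show that each of them is non-zero.

A point over the vertex is a limit of the points $cE_\alpha$ of the same fiber, and its weight restricts to theirs. We may thus assume that $\zeta\in\OO_\Psi$ for a connected proper subdiagram $\Psi$. After enlarging $\Psi$, we may assume it has rank $5$, so that $T_\Psi\cong\G_m$ is contained in $T_\zeta$.

We now let $X$ vary. The map to $\mc A$ becomes smooth, so the preimage of $\mc S\times\OO_\Psi$ is smooth over $\mc S\times\OO_\Psi$. We can therefore lift $X$, the chart and $\zeta$ to the Witt ring $\oo$ of $k$, with $\zeta$ remaining in $\OO_\Psi$. We can also arrange that no $X_\beta$ with $\beta\in\Psi$ vanishes at the geometric generic point $\zeta'$ of the lift. The orbit of $\zeta'$ is then closed, and its stabilizer is $T_\Psi$.

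By \eqref{cartier}, applied to a suitable $E_\chi$, the geometric generic fiber of $\bar J(X_\oo)$ is singular at the image of $\zeta'$. Let $D'$ be the image of an ample divisor on a projective small resolution of this fiber. Then $D'$ is not Cartier at that point, since otherwise the resolution would be an isomorphism there. So $\wt_{\zeta'}(D')\ne0$.

After a finite extension of $\oo$, we may take the closure of $D'$ in $\bar J(X_\oo)$. By Proposition \ref{local}, it defines a $T$-linearized line bundle on the chart over $\oo$. The restriction of this bundle to $V$ is $L_D$, where $D$ is the specialization of $D'$. The weight of $T_\Psi$ is constant along the lift of $\zeta$. Hence $\wt_\zeta(D)\neq0$.
\end{proof}

Note that the lift of $X$ in this proof depends on $\zeta$. The generic divisor itself is not required to lift.

\subsection{Good reduction and the symplectic form}

\begin{proof}[Proof of Theorem \ref{reduction}]
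Let $M$ be the given resolution. Let $D$ be the closure in $\bar J(X)$ of the image of an ample divisor on $M$, and let $D_0$ be its specialization. Choose a generic divisor $D_1$ on $\bar J(X_k)$.

Cover $\bar J(X)$, in the \'etale topology, by finitely many quotients $V\git T$ over $\oo$, such that on each special fiber $D_1$ is linearly equivalent to some $E_\chi$. For $n\gg0$, the divisor $nD_0+D_1$ is generic, and each $nD+E_\chi$ is relatively ample on $M$. The $\Proj$ of the algebra of $nD+E_\chi$ over $V\git T$ is the quotient of a semistable locus. So it is flat over $B$, and its formation commutes with base change. Its two fibers are the restrictions of $M$ and of $J_{nD_0+D_1}$. In particular, it is smooth over $\oo$.

On the overlap of two such quotients, $E_\chi-E_{\chi'}$ corresponds, by Proposition \ref{local}, to a linearized line bundle. This bundle is equivariantly trivial on the special fiber. An invariant trivializing section lifts, by linear reductivity. So $E_\chi-E_{\chi'}$ is Cartier near the special fiber, and the two birational modifications agree there. They also agree on the generic fiber. Hence they glue to the required algebraic space.
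\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lift $X$ to the Witt ring $\oo$ in such a way that $X_K$ is general. Then $\bar J(X_K)$ is the hyper-K\"ahler variety of \cite{LSV}. Theorem \ref{reduction} gives a smooth proper algebraic space $\mc J$ over $\oo$ with this generic fiber. Its special fiber $J$ is projective and flat over $B$. This proves (1) and (3), the last sentence of (3) following by specialization.

Let $\sigma$ be a generator of the rank one module $H^0(\mc J,\Omega^2_{\mc J/\oo})$. Its restriction to $J$ is non-zero. It is closed, and it restricts to zero on the fibers and on the zero section of the abelian scheme $\mc J_U\to U$, because this is true over $K$. So it defines a map
\[
T_{U/\oo}\to\pi_*\Omega^1_{\mc J_U/U}.
\]

We identify the target. In every characteristic, the $1$-forms on $\operatorname{Alb}F$ inject into $H^0(F,\Omega^1_F)$ \cite{Igu}. By the tangent bundle theorem \cite[(4.4)]{AK}, $\Omega^1_F$ is the dual of the tautological bundle, up to a line bundle from the base. Thus the linear forms on the hyperplane also inject into $H^0(F,\Omega^1_F)$. This gives two saturated subsheaves of the direct image of $\Omega^1_F$ on $U$. They agree over $K$, so they are equal. Hence $\pi_*\Omega^1_{\mc J_U/U}\cong T_{U/\oo}\otimes\mc L$ for a line bundle $\mc L$.

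In characteristic zero, the symplectic form induces on each fiber a non-zero multiple of this identification (\cite[\S8.5.2]{DM}, \cite[\S12]{CG}). Our map is therefore multiplication by a section of $\mc L$ with no zeros on $U_K$.

If this section had a zero, it would vanish on all of $U_k$. Then $\sigma|_J$ would be, over $U_k$, the pullback of a form on the base. Since it vanishes on the zero section, it would be zero, a contradiction. So the Pfaffian of $\sigma$ has no zeros on $\mc J_K\cup\mc J_U$. The complement of this open set has codimension at least two in $\mc J$, and so $\sigma$ is non-degenerate everywhere.
\end{proof}

\begin{rem}\label{nonclosed}
One cannot work over an arbitrary field. Let $k$ be the function field of the variety of complex cubic forms $\det M+x_5Q$, where $M$ is a $3\times3$ matrix of linear forms in $x_0,\dots,x_4$. Let $X$ be the generic cubic of this family. It is a very general cubic containing a cubic scroll $\Sigma$. Its primitive algebraic cohomology is generated by $\delta=[\Sigma]-h^2$, where $h$ is the hyperplane class, and $\delta^2=4$. Transposing $M$ shows that some element of the Galois group sends $\delta$ to $-\delta$.

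Suppose that $J_U$ has a smooth projective symplectic compactification $\pi:J\to B$ over $k$. By \cite[Thm.~5.1 and Lem.~3.2]{Sac}, the geometric Mordell--Weil group is $\Z\delta$ and the geometric Picard number is $3$. So the Galois invariant classes are spanned over $\Q$ by $\Theta$ and $\pi^*\mc O(1)$. By \cite[Thm.~D]{DMS}, their orthogonal complement contains an algebraic class of square $-4$. Such a class is a wall divisor \cite{MO}, so it is not orthogonal to any ample class. This contradicts the projectivity of $J$ over $k$.
\end{rem}

\end{document}
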